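\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\mean}[1]{\frac1{|#1|}\int_{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[The stress tensor and regularity for inner variations]
{The stress tensor of quasiregular maps in higher dimensions and regularity theorems for inner variations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A locally Lipschitz quasiregular map between Riemannian manifolds of dimension $n\ge3$ that is critical for the Dirichlet energy under inner variations is shown to be smooth and harmonic. For bi-Lipschitz maps, this answers in all dimensions a question that Eells and Lemaire raised for surfaces. We prove the same for the area functional when the slope stays below $3$, and deduce the Lawson--Osserman conjecture for a class of maps with arbitrarily large gradient. The proofs combine a strongly subharmonic function of the differential with a nonnegative matrix field whose double divergence vanishes.
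\end{abstract}
\maketitle

\section{Introduction}

Let $f:(M,g)\to(N,\tilde g)$ be a locally Lipschitz map between smooth oriented Riemannian manifolds of the same dimension $n$. We call $f$ \emph{inner critical} for the Dirichlet energy if the energy is stationary under compactly supported reparametrizations of $M$. Equivalently, the stress tensor is weakly divergence free:
\begin{equation}\label{E}
\dv_g\Big(\frac12|df|^2g-f^*\tilde g\Big)=0 .
\end{equation}
For a $C^2$ map the left hand side equals $-\lan\tau(f),df\ran$, where $\tau(f)$ is the tension field \cite{be}. So an inner critical $C^2$ diffeomorphism is harmonic. For a Lipschitz map this product has no meaning. The difference matters when the energy is minimized among homeomorphisms, because inner variations preserve that class while general outer variations do not.

For surfaces, \eqref{E} says that the Hopf differential is holomorphic, and Eells--Lemaire \cite{el} asked when this implies harmonicity. Some hypothesis is needed \cite{j}, and Lipschitz solutions of inner variational equations can even be nowhere $C^1$ \cite{d}. H\'elein \cite{h} gave a positive answer for quasiconformal homeomorphisms. Iwaniec--Kovalev--Onninen did so for planar homeomorphisms of finite energy \cite{iko1}, and they showed that planar solutions with nonnegative Jacobian are locally Lipschitz \cite{iko2}. These arguments are specific to two variables. For $n\ge3$ the question has, to our knowledge, remained open even for bi-Lipschitz maps between Euclidean domains.

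The area functional leads to a parallel problem. A map $f:\Omega\subset\R^n\to\R^n$ is inner critical for the area of its graph if
\begin{equation}\label{V}
\partial_j\big(\sqrt{\det g}\,g^{ij}\big)=0,\qquad g=I+Df^TDf .
\end{equation}
Lawson--Osserman \cite[Conjecture 2.1]{lo} conjectured that Lipschitz weak solutions $u$ of the minimal surface system
\begin{equation}\label{MSS}
\partial_j\big(\sqrt{\det g}\,g^{ij}\partial_iu\big)=0,\qquad g=I+Du^TDu,
\end{equation}
are also inner critical. Hirsch--Mooney--Tione \cite{hmt} proved this for $n=2$. Their key step is to pass to $f=u^{-1}$, which solves \eqref{V}, and to prove the regularity of quasiconformal solutions of \eqref{V}. They point out that each step of their proof depends on the dimension being two. In higher dimensions, Tsai--Wang \cite{tw} proved the conjecture by calibrations for maps whose $2$-dilation is small in terms of their rank.

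In this paper we treat both equations for all $n\ge3$. Recall that $f$ is \emph{quasiregular} if $|df|^n\le KJ_f$ almost everywhere for some constant $K$, where $J_f$ is the Jacobian.

\begin{thm}\label{main1}
Let $f:M^n\to N^n$, $n\ge 3$, be locally Lipschitz, quasiregular and inner critical for the Dirichlet energy. Then $f$ is smooth and harmonic. In particular, an inner critical bi-Lipschitz homeomorphism is a harmonic diffeomorphism.
\end{thm}

There is no restriction on $K$, on the Lipschitz constant, or on the curvatures. It follows, for instance, that if $M$ and $N$ are not diffeomorphic, then the energy has no critical point among the bi-Lipschitz homeomorphisms from $M$ to $N$.

\begin{thm}\label{main2}
Let $f:\Omega\subset\R^n\to\R^n$, $n\ge3$, be a locally Lipschitz quasiregular weak solution of \eqref{V}, and let $\la_1,\dots,\la_n$ be the singular values of $Df$. Suppose there are $\beta_0<3$ and $\Lambda<\sqrt2$ such that at almost every point
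\begin{equation}\label{cond}
\prod_i(1+\la_i^2)^{\frac12}\le\beta_0\qquad\text{or}\qquad\max_{i\ne j}\la_i\la_j\le\Lambda .
\end{equation}
Then $f$ is real analytic and its graph is minimal.
\end{thm}

\begin{cor}\label{LO}
Let $u:\Omega\subset\R^n\to\R^n$, $n\ge3$, be a locally bi-Lipschitz weak solution of \eqref{MSS}, and suppose that the reciprocals of the singular values of $Du$ satisfy \eqref{cond}. Then $u$ is real analytic, and hence inner critical.
\end{cor}

This covers every bi-Lipschitz $u$ that does not decrease two-dimensional areas, a range opposite to that of \cite{tw}.

Our starting point is the method of Jost--Xin--Yang \cite{jxy}. The slope $v=\prod(1+\la_i^2)^{1/2}$ is not convex on the region $\{v<3\}$ of the Grassmann manifold, yet they proved that $\Delta v\ge K_0|B|^2$ on a minimal graph with $v\le\beta_0<3$. Where $v$ comes close to its supremum, the Harnack inequality then makes the energy of the Gauss map small, and the Gauss image shrinks. For the Dirichlet energy the same role is played by $\frac12|df|^2$.

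Our maps have no second derivatives, so this argument is available only on the regular set. To cross the boundary of that set we use the room left by \emph{strong} subharmonicity: a small multiple of $\det Df$ may be subtracted. After this subtraction, the gap between the function and its supremum, plus $|Df-A|^2$ for a constant matrix $A$, is comparable to a matrix field with vanishing double divergence (Theorem \ref{pos}). This holds for weak solutions. A nonnegative, uniformly elliptic field of this kind cannot be small on a ball without being small on a larger ball, by the doubling property of adjoint solutions \cite{b,fs}. A second algebraic identity yields a Caccioppoli inequality near the supremum, and from it we obtain regularity by the blow-up method of Evans \cite{e}.

\section{Stress tensors and Jordan angles}

We write $X:Y=\tr(X^TY)$ and $|X|^2=X:X$, and take divergences row by row. For $n\times n$ matrices put $g_X=I+X^TX$ and $v(X)=\sqrt{\det g_X}$. We treat the energy case (E) and the volume case (V) together, with the notation
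\[
\begin{array}{lllll}
\text{(E)}&\Phi(X)=\frac12|X|^2,&S(X)=\Phi(X)I-X^TX,&G_X=I,&\Gamma_X=I,\\[3pt]
\text{(V)}&\Phi(X)=v(X),&S(X)=v(X)g_X^{-1},&G_X=g_X^{-1},&\Gamma_X=S(X).
\end{array}
\]
By a \emph{solution} we mean a locally Lipschitz map with $J_f\ge0$ a.e.\ that satisfies \eqref{E} in case (E), and \eqref{V} and \eqref{cond} in case (V). A point is \emph{regular} if near it $f$ is smooth and is harmonic, respectively has minimal graph. The remaining points form the closed set $\Sing f$.

In case (E), oriented coordinates centered at $p$ and $f(p)$ are called \emph{normalized at $p$} if both metrics equal $I$ at the origin. In such coordinates \eqref{E} reads
\begin{equation}\label{loc1}
\dv\widetilde S(x,f,Df)=F,
\end{equation}
where $\widetilde S$ is smooth, $\widetilde S(0,0,\cdot)=S$, and $F$ is bounded. Writing $F=\partial_1\int_0^{x^1}F$, we obtain on a ball about the origin
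\begin{equation}\label{loc2}
\dv\big(S(Df)+R\big)=0,\qquad|R(x)|\le C|x| .
\end{equation}
To normalize at a nearby point $y$ it suffices to make affine changes of coordinates with linear parts $I+O(|y|)$, and the constant in \eqref{loc2} stays uniform. In case (V) we only translate, and \eqref{loc1}, \eqref{loc2} hold with $\widetilde S=S$, $F=0$, $R=0$.

In the algebraic statements below we assume
\begin{equation}\label{range}
|A|\le L,\qquad|X|\le L,\qquad\det A\ge d_0>0,\qquad Z:=X-A,
\end{equation}
and the positive constants $c,C$ depend only on $n,L,d_0$. For a unit vector $\xi$ put $Z_\tau=Z(I-\xi\otimes\xi)$ and
\[
\sigma=|Z_\tau|\quad\text{in case (E)},\qquad\sigma=|Z_\tau|+|v(X)-v(A)|\quad\text{in case (V)}.
\]

\begin{lem}\label{rank1}
If $Z=a\otimes\xi$, then for some number $q$ with $c|a|^2\le q\le C|a|^2$,
\[
S(X)\xi-S(A)\xi=-\lan G_A\xi,\xi\ran\Gamma_AA^Ta-q\,\Gamma_A\xi+O(\sigma|a|).
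\]
In particular,
\begin{equation}\label{symbol}
\big(DS(A)[a\otimes\xi]\big)\xi=-\lan G_A\xi,\xi\ran\Gamma_AA^Ta .
\end{equation}
\end{lem}

\begin{proof}
In case (E) the left hand side equals $-A^Ta-\frac12|a|^2\xi$.

In case (V), the graphs of $A$ and $X$ share the $(n-1)$-plane $T_\tau$ lying over $\xi^\perp$. Let $v_\tau$ be its area factor. Let $z_X$ be the component of $(\xi,X\xi)$ orthogonal to $T_\tau$, and let $\nu_X=z_X/|z_X|$. Then $v(X)=v_\tau|z_X|$, and the gradient of $\lan x,\xi\ran$ on the graph of $X$ is $\nu_X/|z_X|$. If $\pi$ denotes the projection of $\R^n\times\R^n$ to the first factor, it follows that
\[
S(X)\xi=v_\tau\,\pi(\nu_X),\qquad\lan G_X\xi,\xi\ran=|z_X|^{-2}.
\]
The vector $\hat a=z_X-z_A$ is the component of $(0,a)$ orthogonal to $T_\tau$, so $c|a|\le|\hat a|\le|a|$. Put $t=|z_X|-|z_A|$, so that $|t|\le\min(\sigma,|a|)$. From
\[
|z_A|(\nu_X-\nu_A)=\hat a-t\nu_X,\qquad\lan\hat a,\nu_A\ran=t+\frac{t^2-|\hat a|^2}{2|z_A|}
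\]
we get
\[
\nu_X-\nu_A=\frac{\hat a-\lan\hat a,\nu_A\ran\nu_A}{|z_A|}-\frac{|\hat a|^2}{2|z_A|^2}\nu_A+O(\sigma|a|).
\]
The first numerator is the component of $(0,a)$ normal to the graph of $A$, and $\pi$ maps it to $-g_A^{-1}A^Ta$. Applying $v_\tau\pi$ proves the claim with $q=|\hat a|^2/(2|z_A|^2)$.
\end{proof}

\begin{lem}\label{normal}
There is a matrix valued polynomial $\mathcal N_A$ such that $\dv\mathcal N_A(Df)=0$ for every Lipschitz map $f$, and
\[
\big\lan(S(X)+\mathcal N_A(X))\xi,\xi\big\ran=\big(\Phi(A)-\Phi(X)\big)\lan G_A\xi,\xi\ran+P_0
\]
for all unit vectors $\xi$, where $c\sigma^2\le P_0\le C|Z|^2$.
\end{lem}

\begin{proof}
In case (E) put
\begin{equation}\label{null}
\mathcal L_A(X)=(A:Z)I-Z^TA .
\end{equation}
With $\phi=A^T(f-Ax)$ we have $\mathcal L_A(Df)=(\dv\phi)I-D\phi^T$, which is divergence free. Moreover $\lan\mathcal L_A(X)\xi,\xi\ran=A_\tau:Z_\tau$ and $\lan S(X)\xi,\xi\ran=|X_\tau|^2-\Phi(X)$. So $\mathcal N_A=-S(A)-2\mathcal L_A$ gives $P_0=|Z_\tau|^2$.

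In case (V) let $m_X(\xi)\in\Lambda^{n-1}\R^{2n}$ be the image of the $(n-1)$-vector $*\xi$ under $x\mapsto(x,Xx)$. It is linear in $\xi$, and $|m_X(\xi)|^2=v(X)^2\lan G_X\xi,\xi\ran$. Define
\[
\lan\mathcal N_A(X)\xi,\eta\ran=\lan S(A)\xi,\eta\ran-\frac2{v(A)}\lan m_X(\xi),m_A(\eta)\ran .
\]
Each row of $\mathcal N_A(Df)$ is dual to the pull-back of a constant $(n-1)$-form under $x\mapsto(x,f(x))$, so it is divergence free. Expanding the square shows that the identity holds with
\[
P_0=v(X)\Big|\frac{m_X(\xi)}{v(X)}-\frac{m_A(\xi)}{v(A)}\Big|^2 .
\]
In an orthonormal basis adapted to $\xi$, the components of $m_X(\xi)$ include, up to sign, $1$ and the entries of $X_\tau$. Thus $P_0$ dominates $|v(X)^{-1}-v(A)^{-1}|^2+|X_\tau/v(X)-A_\tau/v(A)|^2\ge c\sigma^2$. The upper bound is clear.
\end{proof}

We also need an identity on the Grassmann manifold. Let $T_X$ be the oriented graph of $X$, viewed also as a unit $n$-vector, and put $w=\lan T_X,T_A\ran$. Then
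\begin{equation}\label{w}
1-w=\tfrac12|T_X-T_A|^2\ge c|Z|^2 .
\end{equation}
For $e\in\R^{2n}$ define $Y_e(X)\in T_X$ by
\begin{equation}\label{Y}
\lan Y_e(X),z\ran=\lan\Pi_{T_X}e,z\ran-\lan T_X,z\wedge\iota_eT_A\ran\qquad(z\in\R^{2n}),
\end{equation}
where $\Pi$ is orthogonal projection and $\iota$ is interior multiplication. Note that $Y_e(A)=0$. Let $\mathcal W$ be the compact set of matrices $O_1\diag(d_1,\dots,d_n)O_2$ with $O_1,O_2\in SO(n)$ and
\begin{equation}\label{W}
|d_i|\le1,\qquad d_i+d_j\ge0\ \ (i\ne j),\qquad d_1\le1-\tfrac1n .
\end{equation}
Its elements are contractions. An orthogonal element has $d_1=-1$ and $d_2=\dots=d_n=1$, hence determinant $-1$.

\begin{lem}\label{jordan}
Let $X\ne A$. Let $e_1,\dots,e_n\in\R^n\times\{0\}$ be the columns of $g_A^{1/2}$, and let $e_k^\perp$ be their components normal to $T_A$. Then there is $W\in\mathcal W$ with
\[
\sum_k\lan Y_{e_k}(X),e_k^\perp\ran=(1-w)\big(|A|^2-A:W\widetilde X\big),\qquad\widetilde X=Xg_X^{-1/2}g_A^{1/2}.
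\]
\end{lem}

\begin{proof}
There are an oriented orthonormal basis $a_i$ of $T_A$, an orthonormal basis $b_i$ of $T_A^\perp$, and Jordan angles $\theta_i$, such that the vectors $t_i=\cos\theta_i\,a_i+\sin\theta_i\,b_i$ form an oriented basis of $T_X$. We may arrange $\cos\theta_i\ge|\cos\theta_1|$ for $i\ge2$. The vectors $\nu_i=-\sin\theta_i\,a_i+\cos\theta_i\,b_i$ span $T_X^\perp$. With $w_i=\prod_{j\ne i}\cos\theta_j$ we have $w=w_i\cos\theta_i$, and
\begin{align*}
\lan Y_e(X),b_i\ran&=\sin\theta_i\lan e,t_i\ran-w_i\sin\theta_i\lan e,a_i\ran\\
&=\lan e,b_i-\cos\theta_i\,\nu_i\ran-w_i\lan e,\cos\theta_i\,b_i-\nu_i\ran\\
&=(1-w)\big(\lan e,b_i\ran-d_i\lan e,\nu_i\ran\big),\qquad d_i:=\frac{\cos\theta_i-w_i}{1-w}.
\end{align*}
These numbers satisfy \eqref{W}. Indeed,
\begin{align*}
(1-w)^2(1-d_i^2)&=(1-w_i^2)\sin^2\theta_i\ge0,\\
(1-w)(d_i+d_j)&=(\cos\theta_i+\cos\theta_j)\Big(1-\prod_{k\ne i,j}\cos\theta_k\Big)\ge0,\\
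(1-w)(1-d_1)&=(1-\cos\theta_1)(1+w_1)\ge\frac1n\sum_i(1-\cos\theta_i)\ge\frac{1-w}n .
\end{align*}

Identify $\R^n$ with $T_X^\perp$ by the isometry $y\mapsto(-X^Ty',y')$, where $y'=(I+XX^T)^{-1/2}y$, and do the same for $A$. These isometries respect the induced orientations. So does the map $\nu_i\mapsto b_i$, since it is the restriction of a rotation of $\R^{2n}$ taking $T_X$ to $T_A$. Hence $\nu_i\mapsto d_ib_i$ is represented by some $W\in\mathcal W$. The component of $(x,0)$ normal to $T_X$ is represented by $-Xg_X^{-1/2}x$. Thus the components of $e_k$ normal to $T_A$ and $T_X$ are the $k$-th columns of $-A$ and $-\widetilde X$. Summing over $k$ gives the formula.
\end{proof}

\section{Subharmonic functions}

For small $\ep\ge0$ we define
\begin{equation}
\Psi(X)=\Phi(X)-\ep\det X .
\end{equation}
Let $\Delta$ be the Laplace--Beltrami operator of the metric $g$ in \eqref{E}, respectively \eqref{V}. It is uniformly elliptic. On the regular set we have $|\Delta\eta|\le C\|\eta\|_{C^2}$ for any function $\eta$ of $x$. In case (V) this holds because the coordinates are harmonic, so that $\Delta=g^{ij}\partial_i\partial_j$.

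\begin{pro}\label{sub}
Let $f$ be a solution on a relatively compact coordinate ball. There are $\ep_1,K_1,K_2>0$ such that for $0\le\ep\le\ep_1$,
\begin{equation}\label{subeq}
\Delta\Psi(Df)\ge K_1|D^2f|^2-K_2
\end{equation}
at every regular point of the ball.
\end{pro}

\begin{proof}
In case (E), differentiating the harmonic map equation gives $|\Delta(\partial_kf^\alpha)|\le C(1+|D^2f|)$. For small $\ep$ the function $\Psi$ is uniformly convex on a ball containing the range of $Df$. The chain rule gives \eqref{subeq}.

In case (V), let $B=(h_{\alpha,ij})$ be the second fundamental form of the graph. We claim that $\Delta v\ge K_0|B|^2$ with $K_0>0$. Under the first alternative in \eqref{cond} this is \cite[Theorem 3.1]{jxy}: on a submanifold with parallel mean curvature, the inequality holds with $K_0=K_0(\beta_0)$ at each point where $v\le\beta_0<3$.

Under the second alternative it is due to Wang \cite{w} for $\Lambda<1$ and to Ding--Jost--Xin \cite{djx} for $\Lambda<\sqrt2$. We recall the argument. By \cite[Proposition 3.1]{jxy},
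\[
\Delta\log v=|B|^2+\sum_{\alpha,j}\la_\alpha^2h_{\alpha,\alpha j}^2+\sum_{\alpha\ne\beta,\,j}\la_\alpha\la_\beta h_{\alpha,\beta j}h_{\beta,\alpha j}.
\]
Discard the middle sum. What remains splits into the squares $h_{\alpha,\alpha\alpha}^2$ and blocks of the forms
\[
x^2+2y^2+2p_1xy,\qquad2(x^2+y^2+z^2)+2(p_1xy+p_2yz+p_3zx),
\]
with $0\le p_i\le\Lambda$. These are affine in $p$ and nonnegative at the vertices of the cube $[0,\sqrt2]^3$. Hence $\Delta v\ge v\,\Delta\log v\ge(1-\Lambda/\sqrt2)|B|^2$.

The Gauss map is harmonic, and $\det$ is a smooth function on the graph chart of the Grassmann manifold. Therefore $|\Delta\det Df|\le C|B|^2$. Since $|B|\ge c|D^2f|$, we obtain \eqref{subeq} for small $\ep$.
\end{proof}

The next statement takes the place of \eqref{subeq} when $f$ is only Lipschitz. It requires $\ep>0$.

\begin{thm}\label{pos}
There is $\ep_2=\ep_2(n,L,d_0)>0$ with the following property. For $0<\ep\le\ep_2$ and $A$ as in \eqref{range}, there are a constant matrix $H$ and a smooth matrix valued function $\mathcal M_A$ such that
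\begin{equation}\label{dd}
\dv\dv\big(\mathcal M_A(Df)-(I-\ep H)S(Df)\big)=0
\end{equation}
for every Lipschitz map $f$, and for $|X|\le L$ and $|\xi|=1$,
\begin{equation}\label{Mpos}
\begin{gathered}
\lan\mathcal M_A(X)\xi,\xi\ran=\big(\Psi(A)-\Psi(X)\big)\lan G_A\xi,\xi\ran+P,\\
c\,\ep|Z|^2\le P\le C|Z|^2 .
\end{gathered}
\end{equation}
\end{thm}

\begin{proof}
Put $H=\det A\,(A^TA)^{-1}\Gamma_A^{-1}$ and $r(X)=S(X)-S(A)-DS(A)[Z]$. With $\cof A=\det A\,A^{-T}$, define
\[
\mathcal M_A(X)=S(X)+\mathcal N_A(X)+\ep\big((\cof A:Z)\,G_A-Hr(X)\big).
\]
The difference $\mathcal M_A-(I-\ep H)S$ is the sum of $\mathcal N_A$, a constant, and $\ep\,\ell(Z)$, where
\[
\ell(Z)=(\cof A:Z)\,G_A+H\,DS(A)[Z].
\]
Since $H\Gamma_AA^T=\det A\,A^{-1}$, formula \eqref{symbol} gives $\lan\ell(a\otimes\xi)\xi,\xi\ran=0$. So the third order constant coefficient operator $f\mapsto\dv\dv\ell(Df)$ has zero symbol. This proves \eqref{dd}.

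Now put $a=Z\xi$ and $X'=A+a\otimes\xi=X-Z_\tau$. On the segment from $X'$ to $X$ we have $|Dr|\le C|Z|$, so $|r(X)-r(X')|\le C\sigma|Z|$. The value of $\sigma$ for $X'$ is at most $C$ times its value for $X$. Lemma \ref{rank1}, applied to $X'$, therefore gives
\[
-\lan Hr(X)\xi,\xi\ran=q\det A\,\lan(A^TA)^{-1}\xi,\xi\ran+O(\sigma|Z|)\ge c|Z|^2-C\sigma|Z|,
\]
where we used $|a|^2\ge|Z|^2-\sigma|Z|$. The determinant is affine on the segment from $A$ to $X'$, so in the same way
\[
\cof A:Z=\det X-\det A+O(\sigma|Z|).
\]
Together with Lemma \ref{normal}, this yields the identity in \eqref{Mpos} with
\[
c\sigma^2+\ep\big(c|Z|^2-C\sigma|Z|\big)\le P\le C|Z|^2 .
\]
Finally $C\ep\sigma|Z|\le c\sigma^2+C'\ep^2|Z|^2$, and the last term is absorbed when $\ep$ is small.
\end{proof}

\section{Energy estimates}

We will use Theorem \ref{pos} through the following form of the doubling property in \cite{b,fs}.

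\begin{lem}\label{doub}
For each $\kappa\in(0,1)$ there are $\psi\in C^2_c(B_4)$ and $C>0$ with the following property. If $\mathcal M$ is a bounded measurable matrix field and $\omega\ge0$ is a measurable function with $\kappa\omega\le\lan\mathcal M\xi,\xi\ran\le\kappa^{-1}\omega$ for all unit $\xi$, then
\[
\int_{B_2}\omega\le C\int_{B_{1/4}}\omega+\int_{B_4}\mathcal M:D^2\psi .
\]
\end{lem}

\begin{proof}
Take $\psi=(9-|x|^2)_+^k$ with $k\ge3$. On $B_3$,
\[
\mathcal M:D^2\psi\ge2k(9-|x|^2)^{k-2}\big(2(k-1)\kappa|x|^2-9n\kappa^{-1}\big)\omega .
\]
For large $k$ the right hand side is nonnegative outside $B_{1/4}$, at least $\omega$ on $B_2\setminus B_{1/4}$, and at least $-C\omega$ on $B_{1/4}$.
\end{proof}

Next we prove a Caccioppoli inequality. It applies to affine comparison maps for which $\Phi$ is almost as large as it is anywhere on the range of $Df$.

\begin{thm}\label{cacc}
There is $\delta=\delta(n,L,d_0)>0$ with the following property. Let $f$ be a solution satisfying \eqref{loc2} and $|Df|\le L$ on $B_\rho$. Let $A$ be as in \eqref{range}, and suppose that
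\begin{equation}\label{top}
\Phi(Df)\le\Phi(A)+\delta\qquad\text{a.e. on }B_\rho .
\end{equation}
Then for every $b\in\R^n$,
\[
\int_{B_{\rho/2}}|Df-A|^2\le\frac C{\rho^2}\int_{B_\rho}|f-Ax-b|^2+C\int_{B_\rho}|R|^2 .
\]
\end{thm}

\begin{proof}
We first show that there are $c,\delta'>0$ such that
\begin{equation}\label{gap}
|A|^2-A:WV\ge c\quad\text{if }W\in\mathcal W,\ \det V\ge0,\ |V|^2\le|A|^2+\delta'.
\end{equation}
If $|V|\le|A|$, then $A:WV\le|A||WV|\le|A||V|\le|A|^2$. Equality would force $WV=A$ and $|WV|=|V|$. Then $V$ is invertible and the contraction $W$ is orthogonal. Hence $\det V=-\det A<0$, which is excluded. Now \eqref{gap} follows by compactness.

Put $\zeta=f-Ax-b$, $X=Df$, and $Z=D\zeta$. Take a cut-off function $\eta$ supported in $B_\rho$, with $0\le\eta\le1$, $\eta=1$ on $B_{\rho/2}$ and $|D\eta|\le C/\rho$.

In case (E), recall \eqref{null} and put
\[
Y=A\big(\mathcal L_A(X)-S(X)+S(A)\big)=A\big(X^TZ-\tfrac12|Z|^2I\big).
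\]
Then $\dv(Y-AR)=0$ and $|Y|\le C|Z|$. Where $Z\ne0$,
\[
Y:Z=\tfrac12|Z|^2\big(|A|^2-A:WX\big),\qquad W=I-\frac{2ZZ^T}{|Z|^2}.
\]
The eigenvalues of $W$ are $1-2z_i^2$ with $\sum z_i^2=1$, so $W\in\mathcal W$. By \eqref{top} and \eqref{gap} we have $Y:Z\ge c|Z|^2$. Testing with $\eta^2\zeta$ gives
\[
c\int\eta^2|Z|^2\le C\int\eta|D\eta||\zeta|\big(|Z|+|R|\big)+C\int\eta^2|Z||R|,
\]
and Young's inequality completes the proof.

In case (V), the tangent vector fields $Y_{e_k}(Df)$ are weakly divergence free on the graph of $f$. For the first term in \eqref{Y} this is \eqref{V}, since $e_k\in\R^n\times\{0\}$. For the second term it is Stokes' theorem for the constant form dual to $\iota_{e_k}T_A$. The matrix $\widetilde X$ of Lemma \ref{jordan} has $\det\widetilde X\ge0$. By the inequality of the arithmetic and geometric means,
\[
|\widetilde X|^2=\tr g_A-\tr(g_Ag_X^{-1})\le|A|^2+n-n\Big(\frac{v(A)}{v(X)}\Big)^{2/n}\le|A|^2+\delta'
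\]
if $\delta$ is small. Lemma \ref{jordan}, \eqref{w} and \eqref{gap} thus give
\[
\sum_k\lan Y_{e_k}(X),e_k^\perp\ran\ge c|Z|^2 .
\]
The function $h_k=\lan e_k^\perp,(x,f-b)\ran=\lan e_k^\perp,(0,\zeta)\ran$ satisfies $|h_k|\le C|\zeta|$, and its gradient on the graph is the tangential part of $e_k^\perp$. We test $Y_{e_k}(Df)$ with $\eta^2h_k$ and sum over $k$. Since $|Y_{e_k}|\le C|Z|$, we obtain $c\int\eta^2|Z|^2\le C\int\eta|D\eta||\zeta||Z|$ and conclude as before.
\end{proof}

\section{A shrinking property for the differential}

\begin{thm}\label{shrink}
Let $f$ be a solution, written in coordinates normalized at the origin. Let $|A_0|\le L-1$ and $\det A_0\ge2d_0$, and let $\delta$ be as in Theorem \ref{cacc}. Suppose that a.e.\ near the origin
\[
|Df|\le L-1,\qquad\Phi(Df)\le\Phi(A_0)+\frac\delta2 .
\]
Then there is $\kappa_0>0$ such that $x_0$ is regular whenever, for some $r>0$,
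\begin{equation}\label{small}
|x_0|+r+\mean{B_r(x_0)}|Df-A_0|^2\le\kappa_0 .
\end{equation}
\end{thm}

\begin{proof}
There are $\kappa_1>0$ and a neighborhood $\mathcal U$ of the origin such that, after normalizing at any $y\in\mathcal U$, Theorem \ref{cacc} applies on all balls $B_\rho$ with $\rho\le\kappa_1$ and for all $A$ with $|A-A_0|\le2\kappa_1$. In these coordinates let $A_{y,\rho}$ be the mean of $Df$ on $B_\rho$, and put
\[
U(y,\rho)=\rho+\mean{B_\rho}|Df-A_{y,\rho}|^2 .
\]
We claim that there are $\vartheta\in(0,\frac14)$ and $\kappa_2>0$ such that
\begin{equation}\label{decay}
U(y,\vartheta\rho)\le\tfrac12U(y,\rho)\quad\text{if }|A_{y,\rho}-A_0|\le\kappa_1\text{ and }U(y,\rho)\le\kappa_2 .
\end{equation}

Suppose that for a given $\vartheta$ this fails along a sequence $(y_j,\rho_j)$ with $U_j=U(y_j,\rho_j)\to0$. Put $A_j=A_{y_j,\rho_j}$ and
\[
\zeta_j(x)=\frac{f(\rho_jx)-\rho_jA_jx-b_j}{\rho_j\sqrt{U_j}},
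\]
with $b_j$ chosen so that $\zeta_j$ has mean zero on $B_1$. Along a subsequence, $A_j\to A$, and $\zeta_j\to\zeta$ weakly in $W^{1,2}(B_1)$ and strongly in $L^2(B_1)$. By \eqref{loc2} and $\rho_j\le U_j$,
\[
\dv\big(DS(A_j)[D\zeta_j]+E_j\big)=0,\qquad|E_j|\le C\sqrt{U_j}\big(1+|D\zeta_j|^2\big).
\]
So $\dv DS(A)[D\zeta]=0$. Since $A$ is invertible, \eqref{symbol} turns this into the scalar equations $G_A:D^2\zeta^\alpha=0$. Hence
\[
|\zeta(x)-\zeta(0)-D\zeta(0)x|\le C|x|^2\qquad\text{on }B_{1/2}.
\]
Apply Theorem \ref{cacc} on $B_{2\vartheta\rho_j}$, with the matrix $A_j+\sqrt{U_j}\,D\zeta(0)$ and the vector $b_j+\rho_j\sqrt{U_j}\,\zeta(0)$. As $|R|^2\le CU_j^2$ there, we get
\[
\limsup_{j\to\infty}\frac{U(y_j,\vartheta\rho_j)}{U_j}\le C\vartheta^2+\vartheta,
\]
with $C$ independent of $\vartheta$. For small $\vartheta$ this is a contradiction, which proves \eqref{decay}.

Now assume \eqref{small}, and let $y\in B_{r/2}(x_0)$. Then
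\[
U(y,r/4)+|A_{y,r/4}-A_0|^2\le C\kappa_0 .
\]
Moreover $|A_{y,\vartheta\rho}-A_{y,\rho}|^2\le\vartheta^{-n}U(y,\rho)$. If $\kappa_0$ is small, \eqref{decay} can therefore be iterated indefinitely, and the means stay within $C\sqrt{\kappa_0}$ of $A_0$. By Campanato's criterion, $Df$ is H\"older continuous near $x_0$, and it is invertible there.

Normalize at $x_0$, put $A=Df(x_0)$, and multiply \eqref{loc1} by the constant matrix $-(\Gamma_AA^T)^{-1}$. By \eqref{symbol}, the linearization of the resulting system satisfies the Legendre--Hadamard condition at $x_0$. Its coefficients are continuous, so G\aa rding's inequality and difference quotients give $f\in W^{2,2}$ near $x_0$. We may now expand the divergence almost everywhere.

In case (E) we find $\lan\tau(f),df\ran=0$, hence $\tau(f)=0$. In case (V) the mean curvature vector is normal to the graph, so it has the form $(-Df^Tb,b)$. Its first component vanishes by \eqref{V}, hence $b=0$. Finally, $C^1$ weakly harmonic maps are smooth, and $C^1$ weak solutions of the minimal surface system are real analytic \cite{m}.
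\end{proof}

\section{Regularity results}

Work in coordinates normalized at a point $p$. Let $\mathcal A(p)$ be the intersection, over all $r>0$, of the essential ranges of $Df$ on $B_r(p)$. It is nonempty and compact, and these essential ranges converge to it as $r\to0$.

\begin{thm}\label{point}
Let $f$ be a solution. If every matrix that maximizes $\Phi$ on $\mathcal A(p)$ is invertible, then $p$ is regular.
\end{thm}

\begin{proof}
Choose $L$ with $|Df|\le L-1$ near $p$, and put $\Phi_*=\max_{\mathcal A(p)}\Phi$. By compactness there are $d_0,\alpha>0$ such that $\det A\ge2d_0$ for all $A\in\mathcal A(p)$ with $\Phi(A)\ge\Phi_*-\alpha$. Fix $\ep$ with
\[
0<\ep\le\min(\ep_1,\ep_2),\qquad\ep L^n\le\min(\alpha,\delta/4).
\]
Let $\Psi_*=\max_{\mathcal A(p)}\Psi$, and call $A\in\mathcal A(p)$ \emph{extremal} if $\Psi(A)=\Psi_*$. Since $0\le\det\le L^n$ on $\mathcal A(p)$, an extremal matrix satisfies $\Phi(A)\ge\Phi_*-\ep L^n$. So every extremal matrix can serve as $A_0$ in Theorem \ref{shrink}.

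Suppose that $p\in\Sing f$. Choose Lebesgue points $x_j\to p$ of $Df$ such that $Df(x_j)$ tends to an extremal matrix. By Theorem \ref{shrink}, $x_j$ is regular for large $j$. Let $y_j$ be a singular point nearest to $x_j$. Then $r_j=|x_j-y_j|$ is positive and tends to $0$. On $B_4$ put
\[
f_j(x)=\frac{f(x_j+r_jx)-f(x_j)}{r_j},\qquad s_j=\operatorname*{ess\,sup}_{B_4}\Psi(Df_j),\qquad\phi_j=s_j-\Psi(Df_j).
\]
Then $\phi_j\ge0$, $s_j\to\Psi_*$ and $\phi_j(0)\to0$.

On $B_1$ the maps $f_j$ are smooth, and we can argue as in \cite[Section 4]{jxy}. For the rescaled operators $\Delta_j$, Proposition \ref{sub} gives
\begin{equation}\label{super}
\Delta_j\phi_j\le-K_1|D^2f_j|^2+K_2r_j^2\qquad\text{on }B_1 .
\end{equation}
The weak Harnack inequality \cite[Theorem 8.18]{gt} yields
\[
\int_{B_{1/2}}\phi_j\le C\big(\phi_j(0)+r_j^2\big)\to0 .
\]
Multiply \eqref{super} by a cut-off function supported in $B_{1/2}$ and integrate by parts twice. This gives
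\[
\int_{B_{1/4}}|D^2f_j|^2\le C\int_{B_{1/2}}\phi_j+Cr_j^2\to0 .
\]
By the Poincar\'e inequality, a subsequence of $Df_j$ converges in $L^2(B_{1/4})$ to a constant matrix $A$. This matrix lies in $\mathcal A(p)$ and has $\Psi(A)=\Psi_*$, so it is extremal. With $\omega_j=\phi_j+|Df_j-A|^2$ we have shown that
\begin{equation}\label{inner}
\int_{B_{1/4}}\omega_j\to0 .
\end{equation}

We now pass beyond $B_1$. On $B_4$ define
\[
\mathcal M_j=\mathcal M_A(Df_j)+\big(s_j-\Psi(A)\big)G_A .
\]
By \eqref{Mpos}, $\lan\mathcal M_j\xi,\xi\ran=\phi_j\lan G_A\xi,\xi\ran+P$. This lies between $\kappa\omega_j$ and $\kappa^{-1}\omega_j$ for some $\kappa>0$ independent of $j$. By \eqref{loc2}, we have $\dv(S(Df_j)+R_j)=0$ with $R_j\to0$ uniformly on $B_4$. Hence \eqref{dd} implies $\int\mathcal M_j:D^2\psi\to0$ for every $\psi\in C^2_c(B_4)$. Lemma \ref{doub} and \eqref{inner} give $\int_{B_2}\omega_j\to0$. In particular,
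\[
\mean{B_{r_j}(y_j)}|Df-A|^2\to0 .
\]
By Theorem \ref{shrink}, $y_j$ is regular for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
By quasiregularity, every nonzero matrix in $\mathcal A(p)$ is invertible. Since $\Phi$ has a strict minimum at $0$, Theorem \ref{point} shows that $\mathcal A(p)=\{0\}$ for each $p\in\Sing f$. Consequently $f\in C^1$, and $Df=0$ on $\Sing f$.

To remove this set, work in a coordinate ball and put $\phi=\Phi(Df)-\Phi(0)$. Let $\eta\ge0$ be a cut-off function. Let $\chi$ be a smooth convex function with $0\le\chi'\le1$ that vanishes near $0$. Then $\chi(\phi)$ vanishes near $\Sing f$, and Proposition \ref{sub} with $\ep=0$ gives
\[
K_1\int\eta\,\chi'(\phi)|D^2f|^2\,d\mathrm{vol}_g\le\int\big(\chi(\phi)\Delta\eta+K_2\eta\big)\,d\mathrm{vol}_g\le C,
\]
with $C$ independent of $\chi$. So $|D^2f|^2$ is integrable over the intersection of $\{Df\ne0\}$ with any compact set. The truncations $(\pm\partial_if^\alpha-t)_+$, $t>0$, are therefore bounded in $W^{1,2}_{\rm loc}$. Letting $t\to0$ we get $f\in W^{2,2}_{\rm loc}$.

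Now $D^2f=0$ a.e.\ on $\{Df=0\}$. Thus the harmonic map equation, respectively the minimal surface system, holds almost everywhere, and hence weakly. As $f\in C^1$, it is smooth, respectively real analytic \cite{m}.

For the last assertion of Theorem \ref{main1}, recall that by degree theory the Jacobian of a bi-Lipschitz homeomorphism has locally constant sign. It is also bounded away from zero. So the map is quasiregular for suitable local orientations, and it is a smooth bijection with invertible differential.
\end{proof}

\begin{proof}[Proof of Corollary \ref{LO}]
As in \cite{hmt}, we pass to a local inverse $f=u^{-1}$. After a reflection it is quasiregular. The graphs of $u$ and $f$ coincide up to exchanging the two factors. System \eqref{MSS} says that the components of $u$ are weakly harmonic on this graph. These components are the independent variables of $f$, so $f$ solves \eqref{V}. By Theorem \ref{main2}, $f$ is real analytic. Its differential is invertible, so $u$ is real analytic too.
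\end{proof}

\medskip
\noindent{\bf Final remarks}
\medskip

Quasiregularity in Theorem \ref{main1} cannot be weakened to $J_f>0$ a.e. The map
\[
f(x)=\big(x^1,\,|x^1|x^2,\,x^3,\dots,x^n\big)
\]
has $J_f=|x^1|$ and is not $C^1$. It induces the same metric as the harmonic map $(x^1,x^1x^2,x^3,\dots,x^n)$, so it satisfies \eqref{E}. The equality of the dimensions is also needed, since every isometric immersion satisfies \eqref{E}, whether or not it is minimal.

Two questions are left open. In the plane, the Lipschitz hypothesis of Theorem \ref{main1} is automatic \cite{iko2}, and we do not know whether the same is true for quasiregular solutions when $n\ge3$. Nor do we know whether \eqref{cond} can be dropped from Theorem \ref{main2}. That condition enters only through Proposition \ref{sub}. Theorem \ref{main2} and Corollary \ref{LO} therefore extend to any compact set of graphical planes on which minimal graphs satisfy $\Delta v\ge K_0|B|^2$ with $K_0>0$.

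\end{document}
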